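\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Hc{\mathcal{H}}
\def\Vc{\mathcal{V}}
\def\Ec{\mathcal{E}}
\def\Pc{\mathcal{P}}
\def\Es{\mathsf{E}}
\def\d{\mathrm{d}}
\def\i{\mathrm{i}}
\def\tr{\operatorname{tr}}

\title{The Measurement-Induced Phase Transition for Normalized Stochastic Schr\"odinger Equations and Random Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a ring of qubits, or of qudits of any fixed dimension, driven by random nearest-neighbour gates and monitored at every site. Since 2018, such systems have been predicted to undergo an entanglement transition at a positive monitoring rate. First, we prove that weak monitoring leaves a volume law for the von Neumann entropy and all R\'enyi entropies, uniformly in time, and that purification then takes a time exponential in the system size. This covers Haar and Clifford brickwork circuits with projective measurements. Then, we give a criterion for an area law and for purification in logarithmic time which does not require projective measurements. Finally, we show that a normalized stochastic Schr\"odinger equation has both phases. All results hold for the Born distribution of the outcomes, with no replica limit and no limit of large local dimension.
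\end{abstract}

\noindent{\bf Keywords.} Open quantum systems, Quantum trajectories, Entanglement, Phase transitions

\medskip
\noindent{\bf MSC2020.} 81P15, 81P42, 82C26, 60H10

\section{Introduction}

This paper concerns the entanglement of a many-body system under observation. On the Hilbert space $H=(\C^q)^{\otimes N}$ of a ring of $N$ sites, we consider the normalized stochastic Schr\"odinger equation
\begin{equation}\label{eq:SNLS}
\begin{aligned}
\d\psi={}&-\i\Hc(t)\psi\,\d t-\frac{\gamma}{2}\sum_{y}\big(Z_y-\langle Z_y\rangle_\psi\big)^2\psi\,\d t\\
&+\sqrt\gamma\sum_y\big(Z_y-\langle Z_y\rangle_\psi\big)\psi\,\d W^y .
\end{aligned}
\end{equation}
Here $\Hc(t)$ is a random nearest-neighbour Hamiltonian, $Z_y$ is an observable at site $y$, $\langle Z_y\rangle_\psi=\langle\psi,Z_y\psi\rangle$, and the $W^y$ are independent Brownian motions. We also consider its discrete counterpart: a brickwork circuit of random two-site unitaries, in which every site is measured with probability $p$ after each layer.

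The unitary dynamics creates entanglement and the measurements destroy it. In one time step, the former adds a bounded amount of entropy to an interval, while the latter act on a positive fraction of its sites. One could thus expect any positive rate to force an area law, that is, a bounded entropy (see the discussion in \cite{CNPS}). Skinner, Ruhman and Nahum \cite{SRN} and Li, Chen and Fisher \cite{LCF} predicted instead that the entropy stays proportional to the length of the interval below a critical rate. Gullans and Huse \cite{GH} predicted that, in this volume-law phase, a mixed state stays mixed for an exponentially long time. Simulations give $p_c\approx0.17$ for Haar gates on qubits \cite{Zab}, and show a similar transition for weak and continuous measurements \cite{SRS}. We refer to \cite{FKNV} for a review.

The mathematical problem is to prove that the two phases exist. For projective measurements, the minimal cut argument of \cite{SRN} gives the area law when $p>1/2$. Percolation also governs the Schmidt rank \cite{SRN} and the exact circuit complexity \cite{SHEF}, but these quantities give no lower bound on the von Neumann entropy. For \eqref{eq:SNLS}, no wire is ever cut, so this argument does not even give the area law. The statistical mechanics models of \cite{BCA,JYVL} involve a replica limit and are solved for $q\to\infty$. Other results concern fault-tolerant circuits \cite{Ah} or dynamics without spatial locality \cite{FHH}.

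The closest work is that of McGinley, Ho and Malz \cite{MHM}. They bound from below the entanglement produced by measuring shallow two-dimensional circuits and random tensor networks. Their bound is a sum over self-avoiding walks, which converges once the depth or the bond dimension exceeds a constant. We owe to them the idea of using a second moment only along a domain wall. In a qubit circuit, however, the bond dimension is two, and decreasing $p$ does not improve the weight of a microscopic wall.

Our method has similarities with that of H\'erouard \cite{He}, who proves well-posedness of normalized equations with unbounded operators and does not consider entanglement. There, solutions are obtained by normalizing a linear equation under a change of measure, following \cite{MR}. Two trajectories with the same noise are then compared through an inequality whose constant is replaced by a random factor that is only integrable. This inequality is used pathwise, and expectations are taken last. It rests on a cancellation, going back to \cite{GG}, by which a symmetric coupling contributes only a squared difference of averages.

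Both ideas have analogues here, local in space and time. For weak monitoring, we prove a two-copy inequality which is pathwise in all the noise outside some chosen regions. It carries a random factor of which only the first moment is controlled. The main new estimate shows that, when these regions are large light-cone diamonds, each of them contributes an arbitrarily small constant, even for qubits. For strong monitoring, a similar cancellation gives a damping term, which we combine with disagreement percolation. We obtain in this way both phases of \eqref{eq:SNLS}, and the volume-law phase of the circuits of \cite{SRN,LCF}. We know of no earlier proof of these statements. Our thresholds are far from the numerical ones, and we do not prove that the critical point is unique.

\section{Preliminaries and main results}

Fix $q\ge2$ and an even integer $N\ge4$. Sites are indexed by $\Z_N$, and the basis of $\C^q$ by $[q]=\{0,\dots,q-1\}$. We write $|\cdot|$ for the norm of a vector. The operator, trace and Hilbert--Schmidt norms are $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$. For $A\subset\Z_N$, the partial trace of $\rho$ over $A^c$ is $\rho_A$. The von Neumann entropy is $S(\rho)=-\tr\rho\log\rho$.

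A \emph{gate} is a pair $g=(x,s)\in\Z_N\times\Z$ with $x+s$ even. It belongs to layer $s$ and acts on the \emph{bond} $x$, that is, on the sites $x$ and $x+1$. A \emph{monitored circuit} is a family of independent random matrices $K_g$ on $\C^q\otimes\C^q$, defined under a reference probability $\P$, such that
\begin{equation}\label{eq:norm}
\E\,K_g^*K_g=I .
\end{equation}
For an integer $t\ge1$, let $K(t)$ be the product of the layers $1,\dots,t$, with later layers on the left. Given a deterministic density matrix $\rho_0$, the linear evolution, the normalized state and the Born measure are
\begin{equation}\label{eq:born}
\sigma(t)=K(t)\rho_0K(t)^*,\qquad \rho(t)=\frac{\sigma(t)}{\tr\sigma(t)},\qquad \d\Q=\tr\sigma(t)\,\d\P .
\end{equation}
Integrating the layers from last to first gives $\E\tr\sigma(t)=1$. The same argument gives $\E\tr\sigma(t)\le1$ if some of the $K_g$ are replaced by deterministic contractions. The symbol $\E$ always refers to $\P$.

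Recall that a random unitary $U$ is a $2$-design if the map $X\mapsto\E\,U^{\otimes2}X(U^*)^{\otimes2}$ is the same as for the Haar measure. Our first assumption describes weak monitoring.

\begin{assumption}\label{a:weak}
There are $2$-designs $U_g$ on $\C^q\otimes\C^q$ such that the pairs $(K_g,U_g)$ are independent for different $g$, and $\E\|K_g-U_g\|^4\le\varepsilon^4$ for all $g$.
\end{assumption}

\begin{theorem}\label{thm:weak}
There exist $\varepsilon_0,c,C>0$, depending only on $q$, such that the following holds for all $N$ and $t$ under Assumption \ref{a:weak} with $\varepsilon\le\varepsilon_0$.
\begin{enumerate}
\item[(i)] For every $\rho_0$ and every interval $A\subset\Z_N$,
\[
\E_\Q\|\rho_A(t)\|_2\le Ce^{-cr},\qquad r=\min\{t,|A|,N-|A|\}.
\]
\item[(ii)] If $\rho_0=q^{-N}I$, then $\E_\Q\|\rho(t)\|_2\le C\,t\,e^{-cN}$.
\end{enumerate}
\end{theorem}

The von Neumann entropy and all R\'enyi entropies of a state $\rho$ are at least $-\log\|\rho\|\ge-\log\|\rho\|_2$. By Jensen's inequality, (i) and (ii) thus give respectively
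\[
\E_\Q S(\rho_A(t))\ge cr-\log C\qquad\text{and}\qquad \E_\Q S(\rho(t))\ge cN-\log (Ct).
\]
By Markov's inequality, the entropies in (i) exceed $cr/2$ with probability at least $1-Ce^{-cr/2}$. The order $r$ is optimal, since the Schmidt rank is at most $q^{4r}$ when $\rho_0$ is a pure product state.

For strong monitoring, let $K_g^\alpha$, $\alpha\in[q]^4$, be the entries of $K_g$ in the product basis. We ask that one entry typically dominates the others.

\begin{assumption}\label{a:strong}
For all $g$, one has $\sum_{\alpha\ne\beta}\E|K_g^\alpha K_g^\beta|\le q^{-8}/32$.
\end{assumption}

\begin{theorem}\label{thm:strong}
Under Assumption \ref{a:strong}, the following holds for all $N$ and $t$.
\begin{enumerate}
\item[(i)] If $\rho_0$ is a pure product state, then $\E_\Q S(\rho_A(t))\le C$ for every interval $A$, where $C$ depends only on $q$.
\item[(ii)] If $\rho_0=q^{-N}I$, then $\E_\Q\sqrt{1-\tr\rho(t)^2}\le3N2^{-t}$.
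\end{enumerate}
\end{theorem}

We now specify equation \eqref{eq:SNLS}. Let $Z=\operatorname{diag}(0,\dots,q-1)$. Let $h_g$ be independent Hermitian matrices, independent of the noise, such that $\|h_g\|\le\pi$ and $e^{-\i h_g}$ is Haar distributed. On the time interval $(s-1,s]$, the Hamiltonian $\Hc$ is the sum of the $h_g$ of layer $s$. The associated linear equation is
\begin{equation}\label{eq:SSE}
\d u=\Big(-\i\Hc(t)-\frac\gamma2\sum_yZ_y^2\Big)u\,\d t+\sqrt\gamma\sum_yZ_yu\,\d B^y,
\end{equation}
where the $B^y$ are independent Brownian motions under $\P$. We use the following standard facts, conditionally on the $h_g$ (see \cite{BG} or \cite[Section 5]{He}). If $|u(0)|=1$, then $|u|^2$ is a martingale. Under $|u(t)|^2\d\P$, the process $u/|u|$ solves \eqref{eq:SNLS} on $[0,t]$ for some Brownian motions $W^y$, and this solution is unique in law. The change of measure does not affect the law of the $h_g$.

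The state of \eqref{eq:SNLS} is therefore given by \eqref{eq:born}, with $K(t)$ the propagator of \eqref{eq:SSE}. Mixed initial states are included by adding a reference system on which nothing acts.

\begin{theorem}\label{thm:SNLS}
There exist $0<\gamma_0<\gamma_1<\infty$, depending only on $q$, such that equation \eqref{eq:SNLS} satisfies the conclusions of Theorem \ref{thm:weak} for $\gamma\le\gamma_0$, and those of Theorem \ref{thm:strong} for $\gamma\ge\gamma_1$.
\end{theorem}

The other main example is the circuit with projective measurements. Take $K_g=(M_g\otimes M_g')U_g$ with independent factors. Each of $M_g,M_g'$ equals $I$ with probability $1-p$, and equals $\sqrt q\,|a\rangle\langle a|$ with probability $p/q$ for each $a\in[q]$. Under $\Q$, the unitaries and the measurement locations keep their law, and the outcomes follow the Born rule. Since $\E\|K_g-U_g\|^4\le2p(q+1)^4$, we obtain the following result.

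\begin{corollary}
For every $q\ge2$ there is $p_0>0$ such that the Haar brickwork circuit with measurement probability $p\le p_0$ satisfies the conclusions of Theorem \ref{thm:weak}. The same holds for any $2$-design, in particular for uniform two-qubit Clifford gates.
\end{corollary}

Together with the area law for $p>1/2$, this proves that these circuits have a transition.

Sections \ref{sec:weak}, \ref{sec:strong} and \ref{sec:SNLS} contain the proofs of Theorems \ref{thm:weak}, \ref{thm:strong} and \ref{thm:SNLS}. An algebraic computation is deferred to the Appendix.

\emph{Convention:} unless stated otherwise, the constants $C,C_1,C_2$ depend only on $q$. The letter $F$ denotes the operator exchanging two copies of a Hilbert space.

\section{Proof of Theorem \ref{thm:weak}}\label{sec:weak}

By homogeneity, $\E_\Q\|\rho_A(t)\|_2=\E\|\sigma_A(t)\|_2$. We can thus work with the linear evolution and with the norm
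\[
\|\xi\|_*:=\E\|\xi\|_2
\]
on random matrices. For a set $S$ of gates, let $\Es_S$ be the operator which integrates out the variables $(K_g,U_g)$, $g\in S$. These operators are commuting projections, and they are contractions for $\|\cdot\|_*$.

Let $L$ be an even integer, to be chosen. A \emph{probe} is a set of $L/2$ gates of one layer which cover $L$ consecutive sites. For two probes $v,w$, define the projection
\begin{equation}\label{eq:Delta}
\Delta_{vw}:=(\Es_v-\Es_w)^2=\Es_v+\Es_w-2\Es_{v\cup w}.
\end{equation}
It selects the part of a random variable which depends on exactly one of the two probes. Its norm for $\|\cdot\|_*$ is at most $4$. We first show that this part is small for nearby probes, and that the gains multiply. A contour argument then concludes the proof.

\subsection{A pathwise two-copy estimate}

For even $\ell$, the \emph{diamond} of radius $\ell$ centred at a gate $(x_0,s_0)$ is the set of gates with $|x-x_0|+|s-s_0|\le\ell$. We only use diamonds which do not wrap around the ring. The gate of layer $s$ acting on site $y$ belongs to this diamond if and only if
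\begin{equation}\label{eq:consec}
|y-x_0-\tfrac12|+|s-s_0|\le\ell+\tfrac12 .
\end{equation}
Hence a diamond $R$ acts on $n=2\ell+2$ sites, and on each of them during consecutive layers. The whole circuit is therefore a linear function of the ordered product $K_R$ of the gates of $R$, which is a matrix on $(\C^q)^{\otimes n}$. For disjoint diamonds, the dependence is multilinear.

View $K_R$ as a vector for the Hilbert--Schmidt product, and set $[K_R]=|K_R\rangle\langle K_R|$. This is the Choi matrix of the map $X\mapsto K_RXK_R^*$. Define $U_R$ and $[U_R]$ in the same way. An averaged gate $U_g$ depolarizes its two sites, so that
\begin{equation}\label{eq:first}
\E[U_R]=q^{-n}I .
\end{equation}

\begin{lemma}\label{lem:diamond}
Let $\delta\in(0,1)$. There are an even $L$ with $q^{-L/2}\le\delta$ and $\varepsilon_0>0$, depending only on $q$ and $\delta$, with the following property. Let $R$ be a diamond of radius $6L$ whose gates satisfy Assumption \ref{a:weak} with $\varepsilon\le\varepsilon_0$. Let $v,w$ be probes contained in the concentric diamond of radius $3L$. Then $O=\Delta_{vw}[K_R]$ satisfies
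\[
\|\E\,O\otimes O\|\le\delta^2q^{-2n},\qquad n=12L+2.
\]
\end{lemma}

We prove this lemma in the next subsection. Its use is the following.

\begin{proposition}\label{prop:twocopy}
Let $\xi$ be a partial trace of the unnormalized output of a monitored circuit. Let $(R_i,v_i,w_i)$, $1\le i\le k$, be as in Lemma \ref{lem:diamond}, with pairwise disjoint diamonds contained in the circuit. Then
\[
\Big\|\prod_{i=1}^k\Delta_{v_iw_i}\,\xi\Big\|_*\le\delta^k .
\]
\end{proposition}

\begin{proof}
Freeze all the variables outside the diamonds, and let $\E'$ be the expectation over the remaining ones. The product of all the gates with $\rho_0^{1/2}$ is the image of $\bigotimes_iK_{R_i}$ under a linear map $\Lambda$. Therefore
\[
\xi=\Phi\Big(\bigotimes_i[K_{R_i}]\Big),
\]
where $\Phi(X)$ is a partial trace of $\Lambda X\Lambda^*$. The map $\Phi$ is completely positive and depends only on the frozen variables. The matrices $O_i=\Delta_{v_iw_i}[K_{R_i}]$ are Hermitian and independent, and $\xi':=\prod_i\Delta_{v_iw_i}\xi=\Phi(\bigotimes_iO_i)$.

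If $\Psi$ is a positive map and $X$ is Hermitian, splitting $X$ into its positive and negative parts gives $\|\Psi(X)\|_1\le\tr\Psi(|X|)\le\|X\|\tr\Psi(I)$. We apply this to $\Psi=\Phi\otimes\Phi$. By Lemma \ref{lem:diamond},
\begin{equation}\label{eq:pathwise}
\E'\|\xi'\|_2^2=\tr\Big[F\,(\Phi\otimes\Phi)\Big(\bigotimes_i\E\,O_i\otimes O_i\Big)\Big]\le\delta^{2k}\zeta^2,
\qquad \zeta:=\tr\Phi(q^{-nk}I).
\end{equation}
By \eqref{eq:first}, $\zeta$ is the $\E'$-average of the output trace of the circuit in which $K_g$ is replaced by $U_g$ inside the diamonds. That circuit satisfies \eqref{eq:norm}, so $\E\zeta=1$. We take the square root in \eqref{eq:pathwise}, and only then integrate over the frozen variables. This gives $\E\|\xi'\|_2\le\delta^k\E\zeta=\delta^k$.
\end{proof}

The order of the last two operations matters, because $\E\zeta^2$ may grow exponentially with $Nt$.

\subsection{Proof of Lemma \ref{lem:diamond}}

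Fix $L$ and let $\varepsilon\le1$. By telescoping and independence, $K_R-U_R$ is $O(\varepsilon)$ in $L^4(\P)$, with a constant depending on $q$ and $L$. Hence $[K_R]-[U_R]$ is $O(\varepsilon)$ in $L^2(\P)$, and replacing $K_R$ by $U_R$ changes $\E\,O\otimes O$ by $O(\varepsilon)$. Since $\varepsilon_0$ is chosen after $L$, it suffices to prove that
\begin{equation}\label{eq:goal}
q^{2n}\|\E\,O\otimes O\|\longrightarrow0\quad\text{as }L\to\infty,\qquad\text{for }O=\Delta_{vw}[U_R],
\end{equation}
uniformly in the probes.

We put the centre at $(0,0)$ and write $|g|=|x|+|s|$ and $\ell=3L$. Thus $R=\{|g|\le2\ell\}$. The probes lie in $R'=\{|g|\le\ell\}$, which acts on the sites $J=\{-\ell,\dots,\ell+1\}$.

\medskip\noindent\emph{Step 1: reduction to a product of projections.}
For each site, consider the matrices on two copies of that site, with the Hilbert--Schmidt product. The unit vectors $e_+=I/q$ and $e_-=F/q$ satisfy $\langle e_+,e_-\rangle=1/q$. Let $\Vc$ be their span. The products $e_\omega=\bigotimes_ye_{\omega_y}$, $\omega\in\{\pm\}^n$, form a basis of $\Vc^{\otimes n}$.

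Consider a gate on the bond $x$. Conjugating both copies by the same $U_g$ and averaging gives the orthogonal projection $\Pi_x$ onto the span of $e_+\otimes e_+$ and $e_-\otimes e_-$. Averaging the two copies separately gives the orthogonal projection $\Theta_x$ onto $e_+\otimes e_+$. For $S\subset R$, let $M_S$ be the ordered product over $R$ in which a gate contributes $\Theta_x$ if it is in $S$, and $\Pi_x$ otherwise.

For $X=[U_R]$, we have $\E(\Delta_{vw}X\otimes\Delta_{vw}X)=\E(X\otimes\Delta_{vw}X)$ and $\E(X\otimes\Es_SX)=\E(\Es_SX\otimes\Es_SX)$. By \eqref{eq:Delta}, $\E\,O\otimes O$ is thus the Choi matrix of
\[
M=M_v+M_w-2M_{v\cup w}.
\]
Every site meets a gate, so $M$ maps into $\Vc^{\otimes n}$ and vanishes on its orthogonal complement.

The matrices $\pi_a=\bigotimes_y\frac12(I+a_yF)$, $a\in\{\pm1\}^n$, are mutually orthogonal real projections, and they form an orthogonal basis of $\Vc^{\otimes n}$. The Choi matrix of $M$ is therefore
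\[
\sum_{a,b}\frac{\langle\pi_b,M\pi_a\rangle}{\tr\pi_a\,\tr\pi_b}\;\pi_b\otimes\pi_a .
\]
With $f_a=q^n\pi_a/\tr\pi_a$, we obtain
\begin{equation}\label{eq:eigen}
q^{2n}\|\E\,O\otimes O\|=\max_{a,b}|\langle f_b,Mf_a\rangle| .
\end{equation}
The norm $|f_a|$ is exponentially large in $n$. However, $\langle e_\omega,f_a\rangle=\prod_{y:\,\omega_y=-}a_y$, so that
\begin{equation}\label{eq:sup}
|f_a|_\infty=1,\qquad\text{where }|f|_\infty:=\max_\omega|\langle e_\omega,f\rangle| .
\end{equation}

Let $T$ be the ordered product of the $\Pi_x$ over $R_-=\{\ell<|g|\le2\ell,\ s\le0\}$. Let $M_S'$ and $M'$ be defined like $M_S$ and $M$, with $R'$ in place of $R$. By \eqref{eq:consec}, on each site the gates of $R_-$ come before those of $R'$, and the remaining gates come after. The gates of $R\setminus R'$ in layer $0$ are projections acting outside $J$, so they may be counted twice. By the symmetry $s\mapsto-s$,
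\begin{equation}\label{eq:TMT}
M=T^*M'T .
\end{equation}

\medskip\noindent\emph{Step 2: propagation through $R_-$.}
We use the free-fermion structure of the projections $\Pi_x$, observed in \cite{Zn}. Set $\kappa=q/(q^2+1)\le2/5$. In the Appendix we construct operators $d_x$ on $\Vc^{\otimes n}$, for $|x|\le2\ell$, such that
\begin{equation}\label{eq:CAR}
\Pi_x=d_xd_x^*,\qquad\{d_x,d_z\}=0,\qquad\{d_x,d_z^*\}=G_{xz},\qquad|d_xf|_\infty\le C_1|f|_\infty .
\end{equation}
Here $\{\cdot,\cdot\}$ is the anticommutator, $G_{xx}=1$, $G_{x,x\pm1}=-\kappa$, and the other entries of $G$ vanish. It follows that $d_z\Pi_x=\Pi_x(d_z-G_{xz}d_x)$, that is,
\begin{equation}\label{eq:rules}
d_x\Pi_x=0,\qquad d_{x\pm1}\Pi_x=\Pi_x(d_{x\pm1}+\kappa d_x),\qquad d_z\Pi_x=\Pi_xd_z\ \text{ if }|z-x|\ge2 .
\end{equation}
We claim that there are numbers $\theta_{yz}\ge0$ with
\begin{equation}\label{eq:prop}
d_yT=T\sum_z\theta_{yz}d_z,\qquad\sum_z\theta_{yz}\le\phi_y:=5\,(4/5)^{\ell-\max(|y|,\ell)/2}.
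\end{equation}

To see this, move $d_y$ through $T$ from left to right, so that it meets the layers in decreasing order. By \eqref{eq:rules}, a term $d_z$ is destroyed by a gate on the bond $z$. When it passes a gate on a bond $x=z\pm1$, it emits a child $d_x$ with relative weight $\kappa$.

By \eqref{eq:consec}, $R_-$ occupies consecutive layers on each site. Between two gates of $R_-$ on the bond $z+1$ there is thus one on the bond $z$, and the same is true for $z-1$. So each term has at most one child on each side, and generation $k$ has total weight at most $(2\kappa)^k\le(4/5)^k$. For the same reason, a term emitted at $(x,s)$ can only emit at $(x\pm1,s-1)$.

A child of the initial term is emitted at the latest gate of $R_-$ on a bond $y\pm1$. Such a gate satisfies $|g|\le\max(|y|,\ell)+2$. Hence generation $k$ is emitted at gates with $|g|\le\max(|y|,\ell)+2k$.

The initial term is destroyed, because every bond carries a gate of $R_-$. A term emitted at $g=(x,s)$ with $|g|<2\ell$ is destroyed by $(x,s-2)\in R_-$. Only generations $k\ge\ell-\max(|y|,\ell)/2$ can therefore survive. Summing their weights proves \eqref{eq:prop}. Note that
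\begin{equation}\label{eq:phi}
\sum_{|y|\le\ell}\phi_y^2=25(2\ell+1)(4/5)^\ell,\qquad\sum_{|y|\le2\ell}\phi_y^2\le C .
\end{equation}

\medskip\noindent\emph{Step 3: bounds on $Tf_a$.}
The kernel of $d_x$ is the range of $\Pi_x$, which is spanned by the $e_\omega$ with $\omega_x=\omega_{x+1}$. So the common kernel of all the $d_x$ is spanned by $e_+^{\otimes n}$ and $e_-^{\otimes n}$. Let $P$ be the orthogonal projection onto it. We have $PT=P$. The Gram matrix of these two vectors is at least $I/2$, so $|Pf|\le2|f|_\infty$. Combining \eqref{eq:sup}, \eqref{eq:CAR} and \eqref{eq:prop}, we get
\begin{equation}\label{eq:kpart}
|Pd_{y_1}\cdots d_{y_k}Tf_a|\le2\prod_{i=1}^kC_1\phi_{y_i}.
\end{equation}

We have $G\ge(1-2\kappa)I\ge I/5$. The operators $b_x=\sum_z(G^{-1/2})_{xz}d_z$ satisfy the canonical anticommutation relations, and $P=\prod_xb_xb_x^*$. Expanding $I=\prod_x(b_xb_x^*+b_x^*b_x)$ gives, for every $f$,
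\[
|f|^2=\sum_{k\ge0}\frac1{k!}\sum_{y_1,\dots,y_k}|Pb_{y_1}\cdots b_{y_k}f|^2
\le\sum_{k\ge0}\frac{5^k}{k!}\sum_{y_1,\dots,y_k}|Pd_{y_1}\cdots d_{y_k}f|^2 .
\]
We apply this to $Tf_a$ and to $d_yTf_a$. By \eqref{eq:kpart} and \eqref{eq:phi},
\begin{equation}\label{eq:bounded}
|Tf_a|^2\le4\exp\Big(5C_1^2\sum_y\phi_y^2\Big)\le C_2^2,\qquad|d_yTf_a|\le C_1C_2\,\phi_y .
\end{equation}
The constant $C_2$ does not depend on $L$. This is the reason for using diamonds: $\phi_y$ is of order one only near the two lateral corners.

Let $P_J$ be the orthogonal projection onto the common kernel of the $d_y$ with $|y|\le\ell$. It acts on $J$ as the projection onto the span of $e_+^{\otimes J}$ and $e_-^{\otimes J}$. Orthonormalizing only these $d_y$ gives operators $b'_y$ with
\[
I-P_J\le\sum_{|y|\le\ell}b_y'^*b'_y\le5\sum_{|y|\le\ell}d_y^*d_y .
\]
Hence, by \eqref{eq:phi} and \eqref{eq:bounded},
\begin{equation}\label{eq:relaxed}
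|(I-P_J)Tf_a|^2\le C\ell\,(4/5)^\ell .
\end{equation}

\medskip\noindent\emph{Step 4: the inner diamond.}
Let $S$ be one of $v$, $w$, $v\cup w$. The operator $M_S'$ is a product of orthogonal projections which all fix $e_+^{\otimes J}$. Thus $\|M'\|\le4$ and $M'e_+^{\otimes J}=0$.

The vector $e_-^{\otimes J}$ is unchanged up to the first layer which meets $S$. That layer contains at least $L/2$ gates of $S$, and each of them multiplies the norm by $q^{-2}$. So $|M_S'e_-^{\otimes J}|\le q^{-L}$, which gives $\|M'P_J\|\le8q^{-L}$. By \eqref{eq:TMT}, \eqref{eq:bounded} and \eqref{eq:relaxed},
\[
|\langle f_b,Mf_a\rangle|\le|Tf_b|\,\big(8q^{-L}|Tf_a|+4|(I-P_J)Tf_a|\big)\le C\big(q^{-L}+\sqrt\ell\,(4/5)^{\ell/2}\big).
\]
In view of \eqref{eq:eigen}, this proves \eqref{eq:goal} and the lemma. \qed

\subsection{The contour argument}

Set $\nu=4000$ and $\delta=16^{-2\nu}$, and take $L$ and $\varepsilon_0$ from Lemma \ref{lem:diamond}. We treat the two parts of the theorem together. In case (ii) we put $A=\Z_N$ and $r=N/2$. Let $m=\lfloor r/L\rfloor-9$. Since $\|\sigma_A(t)\|_*\le1$, we may assume $m\ge1$.

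\medskip\noindent\emph{Extension of the circuit.}
We append the layers $t+1,\dots,t+1+6L$. They consist of independent Haar gates $K_g=U_g$, except that the gates joining $A$ to $A^c$ are set equal to the identity. In case (ii), we also add Haar layers $-7L,\dots,0$ at the beginning, which leave $\rho_0$ unchanged. Let $\xi$ be the reduction to $A$ of the unnormalized output. It is unitarily equivalent to $\sigma_A(t)$, so
\[
\|\xi\|_*=\E_\Q\|\rho_A(t)\|_2 .
\]

\medskip\noindent\emph{The lattice of probes.}
Choose a gate $(x_0,t+1)$. In case (i), we require $x_0\in\{x_*,x_*+1\}$, where $x_*\in A$ and $x_*+1\notin A$. Let $m'=m$ in case (i), and $m'=\lceil(t+1)/L\rceil$ in case (ii). Consider the rectangle
\[
\{-m,\dots,m\}\times\{-1,0,\dots,m'\},
\]
triangulated by the edges of directions $(1,0)$, $(0,1)$ and $(1,1)$. We identify a vertex $v=(i,j)$ with $j\ge0$ with the probe whose leftmost gate is $(x_0+iL,\,t+1-jL)$.

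The row $j=-1$ carries the boundary condition. In case (i), we define $\Es_{(i,-1)}=0$ for $i<0$ and $\Es_{(i,-1)}=I$ for $i\ge0$. In case (ii), we define $\Es_{(i,-1)}=0$ for all $i$. For every edge $e=\{v,w\}$, set $\Delta_e=(\Es_v-\Es_w)^2$. For a set $\Ec$ of edges, set $\Delta_\Ec=\prod_{e\in\Ec}\Delta_e$.

\begin{lemma}\label{lem:edges}
For every set $\Ec$ of edges, $\|\Delta_\Ec\,\xi\|_*\le16^\nu\,4^{-|\Ec|}$.
\end{lemma}

\begin{proof}
Call an edge regular if both its endpoints $(i,j)$ satisfy $\max(|i|,|j|)\ge9$. Fewer than $\nu$ edges are not regular, so $\Ec$ contains $k\ge|\Ec|-\nu$ regular edges. They are of two types.

First, consider a regular edge between two probes. Attach to it the diamond of radius $6L$ centred at the leftmost gate of one of them. Both probes lie in the concentric diamond of radius $3L$. By the choice of $m$ and by regularity, the diamond lies in the extended circuit, does not wrap around the ring, and contains none of the gates set equal to the identity. Two such diamonds are disjoint when their centres are at $\ell^1$-distance more than $12L$. So each of them meets at most $\nu$ of them, itself included. Among any $k'$ edges of this type, we can thus select at least $k'/\nu$ with disjoint diamonds. By Proposition \ref{prop:twocopy}, the selected edges together give a factor $\delta$ each.

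Second, consider a regular edge $e$ with an endpoint $v$ in the row $j=-1$. If the other endpoint $w$ is also in this row, then $\Delta_e=0$. Otherwise $w$ is a probe in layer $t+1$. If $\Es_v=I$, then $w$ acts on $A^c$. Then $\xi$ does not depend on $w$, and $\Delta_e\xi=(I-\Es_w)\xi=0$. In both cases $\Delta_\Ec\xi=0$ as soon as $e\in\Ec$.

It remains to consider $\Es_v=0$. Then $w$ acts on $A$ and $\Delta_e=\Es_w$. Averaging $k''$ distinct probes of this kind depolarizes $k''L$ sites of $A$. The result is unitarily equivalent to $q^{-k''L}I\otimes\sigma'$, where $\sigma'\ge0$ and $\tr\sigma'=\tr\sigma(t)$. Its norm $\|\cdot\|_*$ is at most $q^{-k''L/2}\le\delta^{k''}$. Each probe belongs to at most two edges of this type.

One of the two types accounts for at least $k/2$ edges of $\Ec$. So there is $\Ec'\subset\Ec$ with $\|\Delta_{\Ec'}\xi\|_*\le\delta^{k/(2\nu)}=16^{-k}$. The other factors commute with $\Delta_{\Ec'}$ and have norm at most $4$. Hence $\|\Delta_\Ec\xi\|_*\le4^{|\Ec|}16^{-k}\le16^\nu4^{-|\Ec|}$.
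\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weak}]
Since the $\Es_v$ are commuting projections, we can write $\xi=\sum_\chi\xi_\chi$, where $\chi$ runs over the $\{0,1\}$-colourings of the vertices and $\Es_v\xi_\chi=\chi_v\xi_\chi$. This is the Hoeffding decomposition of $\xi$. Only colourings with the prescribed values on the row $j=-1$ occur. In case (ii), $\xi$ does not depend on the layers $s\le0$, so in addition $\chi=1$ on the row $j=m'$. The operator $\Delta_e$ keeps $\xi_\chi$ if the edge $e$ is bichromatic, and annihilates it otherwise.

A \emph{contour} is the sequence of edges crossed by a path which enters the rectangle, visits distinct adjacent triangles, and leaves it. At most $2^{k-1}$ contours with $k$ edges start from a given boundary edge. Every triangle has zero or two bichromatic edges. Hence every bichromatic boundary edge starts exactly one contour of bichromatic edges, and two different such contours share no edge.

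In case (i), let $\Pc$ be the set of contours from the edge $\{(-1,-1),(0,-1)\}$ to one of the three other sides of the rectangle. This edge is the only bichromatic one in its row, so every colouring that occurs has a bichromatic contour in $\Pc$.

In case (ii), let $\Pc$ be the set of contours from the side $i=-m$ to the side $i=m$. The first of these sides has an odd number of bichromatic edges, and the rows $j=-1$ and $j=m'$ have none. So again every colouring that occurs has a bichromatic contour in $\Pc$.

In both cases, we conclude that
\[
\prod_{\Gamma\in\Pc}(I-\Delta_\Gamma)\,\xi=0 .
\]
Expand the product. The term of the empty family is $\xi$, and a family containing two contours with a common edge contributes zero. By Lemma \ref{lem:edges},
\[
\|\xi\|_*\le16^\nu\Big(\prod_{\Gamma\in\Pc}\big(1+4^{-|\Gamma|}\big)-1\Big)\le16^\nu(e^\Sigma-1),\qquad \Sigma:=\sum_{\Gamma\in\Pc}4^{-|\Gamma|}.
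\]
Since also $\|\xi\|_*\le1$, it follows that $\|\xi\|_*\le2\cdot16^\nu\,\Sigma$.

Every contour of $\Pc$ has at least $m$ edges, so each starting edge contributes at most $2^{-m}$ to $\Sigma$. There is one starting edge in case (i), and there are $m'+1\le3t$ in case (ii). As $m\ge r/L-10$, the theorem follows with $c=(\log2)/(2L)$.
\end{proof}

\section{Proof of Theorem \ref{thm:strong}}\label{sec:strong}

We again compare two copies driven by the same noise. As in \cite{BFPP}, we measure mixedness by the antisymmetric part of the two-copy vector. We estimate it with the switching argument of disagreement percolation \cite{vdB}, applied to complex amplitudes.

\subsection{A switching lemma}

A \emph{wire} is a pair $(y,s)$ with $y\in\Z_N$ and $0\le s\le t$. The gate $(x,s)$ is attached to the four wires with $y\in\{x,x+1\}$ and time $s-1$ or $s$. Two gates are adjacent if they share a wire, so each gate has at most four neighbours. A \emph{history} $z$ assigns an element of $[q]$ to each wire. Given unit vectors $\varphi_y\in\C^q$, its amplitude is
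\[
w(z)=\prod_y\varphi_y(z(y,0))\prod_gK_g^{z|_g},
\]
where $z|_g\in[q]^4$ lists the values on the wires of $g$.

In case (i), we take for $\varphi_y$ the factors of the initial state, and we call the wires of time $t$ \emph{open}. In case (ii), we take $\varphi_y\equiv q^{-1/2}$, and we call the wires of times $0$ and $t$ open. Set $u=\sum_zw(z)\,|z|_{\rm open}\rangle$. Then $\sigma(t)=|u\rangle\langle u|$ in case (i), and $u$ is a purification of $\sigma(t)$ in case (ii).

Split the open wires into three sets $A_1,A_2,D$, and write $u=\sum_{a\in[q]^D}|a\rangle\otimes u_a$. Let $F_1$ exchange the two copies of $A_1$. A connected set of gates is \emph{crossing} if it is attached both to a wire of $A_1$ and to a wire of $A_2$.

\begin{lemma}\label{lem:switch}
Under Assumption \ref{a:strong},
\[
\E\sum_a|(I-F_1)\,u_a\otimes u_a|\le4\Sigma,\qquad \Sigma:=\sum_{\mathcal C\text{ crossing}}32^{-|\mathcal C|}.
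\]
\end{lemma}

\begin{proof}
The vector $u_a\otimes u_a$ is a sum over the pairs of histories $(z,z')$ which both equal $a$ on $D$. Call a gate split if $z|_g\ne z'|_g$, and call the connected components of the set of split gates clusters.

Consider the pairs with no crossing cluster. For such a pair, exchange $z$ and $z'$ on all the wires of the clusters attached to $A_1$. A gate which is outside these clusters and adjacent to them is not split, so its values do not change. The exchange is therefore an involution which preserves $w(z)w(z')$ and the set of split gates. It swaps the values on $A_1$ and keeps those on $A_2$ and $D$. So the sum over these pairs is annihilated by $I-F_1$.

For the other pairs, we use inclusion--exclusion over the nonempty families of crossing sets which are required to be clusters. Only families of disjoint, non-adjacent sets contribute. Let $S$ be the union of such a family, and let $\partial S$ be the set of its outer neighbours. The requirement is that all the gates of $S$, and none of $\partial S$, be split. The corresponding vector is
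\[
\sum_{\alpha,\beta}\ \prod_{g\in S\cup\partial S}K_g^{\alpha_g}K_g^{\beta_g}\ u_a^\alpha\otimes u_a^\beta,
\]
where $\alpha_g\ne\beta_g$ on $S$ and $\alpha_g=\beta_g$ on $\partial S$. Here $u^\alpha$ is the output obtained when each $K_g$ with $g\in S\cup\partial S$ is replaced by the matrix unit of index $\alpha_g$.

The vectors $u^\alpha$ are independent of these $K_g$. Matrix units are contractions, so $\E|u^\alpha|^2\le1$, and the Cauchy--Schwarz inequality gives $\E\sum_a|u_a^\alpha||u_a^\beta|\le1$. Moreover, $\sum_\alpha\E|K_g^\alpha|^2=q^2$ by \eqref{eq:norm}, and $|\partial S|\le4|S|$. The expected norm of the vector above, summed over $a$, is thus at most
\[
(q^{-8}/32)^{|S|}\,q^{2|\partial S|}\le32^{-|S|}.
\]
Summing over the families bounds the quantity in the lemma by $2(e^\Sigma-1)$. It is also at most $2\E|u|^2=2$, and the claim follows.
\end{proof}

\subsection{Purification and area law}

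We use two elementary facts. First, at most $16^k$ connected sets of $k$ gates contain a given gate, since each of them is covered by a walk of length at most $2k$. Second, if $\mu_a$ is the normalized reduction of a nonzero $u_a$ to $A_1$, then
\begin{equation}\label{eq:anti}
|(I-F_1)\,u_a\otimes u_a|=\sqrt2\,|u_a|^2\sqrt{1-\tr\mu_a^2}.
\end{equation}

For (ii), let $A_1$ and $A_2$ be the wires of times $t$ and $0$, and let $D=\emptyset$. A crossing set has at least $t$ gates and contains one of the $N/2$ gates of the first layer. Thus $\Sigma\le N2^{-t}$. The result follows from Lemma \ref{lem:switch}, \eqref{eq:anti} and $\d\Q=|u|^2\d\P$.

For (i), fix an integer $j\ge0$. Let $D$ consist of the sites of $A$ within distance $j$ of $A^c$, and of the sites of $A^c$ within distance $j$ of $A$. Then $|D|\le4j$. Put $A_1=A\setminus D$ and $A_2=A^c\setminus D$.

A connected set of $k$ gates covers an interval of at most $k+1$ sites. If it is crossing, then $k\ge2j$, and it is attached to the final wire of one of the at most $2k$ sites of $A$ within distance $k$ of $A^c$. Hence
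\[
\Sigma\le\sum_{k\ge2j}2k\,2^{-k}\le C2^{-j}.
\]

Let $u_a'$ be the leading term of the Schmidt decomposition of $u_a$ between $A_1$ and $A_2$. By \eqref{eq:anti},
\[
|u_a-u_a'|^2=|u_a|^2(1-\|\mu_a\|)\le|u_a|^2(1-\tr\mu_a^2)\le|(I-F_1)\,u_a\otimes u_a| .
\]
The vector $\sum_a|a\rangle\otimes u_a'$ has Schmidt rank at most $q^{4j}$ between $A$ and $A^c$. Let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $\rho_A(t)$. The truncated Schmidt decomposition is the best approximation of a given rank, so Lemma \ref{lem:switch} yields
\[
\E_\Q\sum_{i>q^{4j}}\lambda_i\le\E\sum_a|u_a-u_a'|^2\le C2^{-j}.
\]
Finally, Gibbs' inequality with the weights $1/(2i^2)$ gives
\[
S(\rho_A(t))\le\log2+2\sum_i\lambda_i\log i\le\log2+8\log q\sum_{j\ge0}\ \sum_{i>q^{4j}}\lambda_i .
\]
Taking the expectation under $\Q$ proves (i). \qed

\section{Proof of Theorem \ref{thm:SNLS}}\label{sec:SNLS}

During one layer, equation \eqref{eq:SSE} does not couple different gates. Its propagator is thus a circuit of independent matrices $K_g$. After a shift in time, $K_g=X(1)$, where $X$ solves the two-site equation
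\begin{equation}\label{eq:twosite}
\d X=\Big(-\i h-\frac\gamma2(Z_1^2+Z_2^2)\Big)X\,\d s+\sqrt\gamma\,(Z_1X\,\d B^1+Z_2X\,\d B^2),\qquad X(0)=I,
\end{equation}
with $h=h_g$. We argue conditionally on $h$. By It\^o's formula, $X^*X$ is a martingale, which gives \eqref{eq:norm}. It remains to check the two assumptions.

\subsection{Weak monitoring}

The process $e^{\i hs}X(s)$ starts from $I$ and solves a linear equation whose drift and diffusion coefficients have norms at most $C\gamma$ and $C\sqrt\gamma$. For $\gamma\le1$, the Burkholder--Davis--Gundy inequality and Gronwall's lemma give
\[
\E\|X(1)-e^{-\i h}\|^4\le C\gamma^2 .
\]
So Assumption \ref{a:weak} holds with $U_g=e^{-\i h_g}$ and $\varepsilon\le\varepsilon_0$ when $\gamma$ is small enough. Theorem \ref{thm:weak} then applies.

\subsection{Strong monitoring}

Let $u$ and $v$ be two columns of $X$, possibly equal. They are trajectories driven by the same noise, and $\E|u(s)|^2=\E|v(s)|^2=1$. For $a\in[q]^2\subset\mathbb R^2$, the component $u_a$ satisfies
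\[
\d u_a=\Big(-\i(hu)_a-\frac\gamma2|a|^2u_a\Big)\d s+\sqrt\gamma\,u_a\,a\cdot\d B .
\]
Let $a\ne b$ and $Y=u_av_b$. In It\^o's formula for $Y$, the two damping terms and the quadratic covariation combine into a square:
\[
-\frac\gamma2|a|^2-\frac\gamma2|b|^2+\gamma\,a\cdot b=-\frac\gamma2|a-b|^2=:-\lambda .
\]
This is the analogue, for eigencomponents of the couplings, of the cancellation in \cite{GG} and \cite[Section 5.1]{He}. Here it gives a damping rate $\lambda\ge\gamma/2$. We obtain
\[
\d Y=(-\lambda Y+f)\,\d s+\sqrt\gamma\,Y\,(a+b)\cdot\d B,\qquad|f|\le2\pi|u||v| .
\]
Let $\beta$ be the stochastic exponential of $\sqrt\gamma\,(a+b)\cdot B$. Using it as an integrating factor, we have almost surely
\[
|Y(1)|\le e^{-\lambda}\beta(1)+2\pi\int_0^1e^{-\lambda(1-s)}\,\frac{\beta(1)}{\beta(s)}\,|u(s)||v(s)|\,\d s .
\]
The ratio $\beta(1)/\beta(s)$ has mean one and is independent of the past at time $s$. Hence
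\begin{equation}\label{eq:entries}
\E|Y(1)|\le e^{-\gamma/2}+4\pi/\gamma .
\end{equation}
This bounds the product of any two entries of $X(1)$ which lie in different rows.

For entries in different columns, we reverse time. Define the diagonal matrices
\[
D(s',s)=\exp\Big(\sum_{y=1,2}\big(\sqrt\gamma\,Z_y(B^y_{s'}-B^y_s)-\gamma Z_y^2(s'-s)\big)\Big).
\]
The process $D(s,0)^{-1}X(s)$ solves an ordinary differential equation. This gives the pathwise convergent series
\[
X(1)=\sum_{k\ge0}(-\i)^k\int_{0<s_1<\dots<s_k<1}D(1,s_k)\,h\,D(s_k,s_{k-1})\cdots h\,D(s_1,0)\,\d s_1\cdots\d s_k .
\]
Its transpose is the same series for the Hermitian matrix $h^{\mathsf T}$ and the Brownian motion $B_1-B_{1-s}$. So \eqref{eq:entries} also holds for two entries in different columns. Therefore
\[
\sum_{\alpha\ne\alpha'}\E|K_g^\alpha K_g^{\alpha'}|\le q^8\big(e^{-\gamma/2}+4\pi/\gamma\big),
\]
and Assumption \ref{a:strong} holds when $\gamma$ is large enough. Theorem \ref{thm:strong} applies, which completes the proof. \qed

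\appendix
\section{Construction of the operators $d_x$}

We prove \eqref{eq:CAR}. Choose an orthonormal basis $|0\rangle,|1\rangle$ of $\Vc$ such that
\[
e_\pm=\sqrt{\tfrac{q+1}{2q}}\,|0\rangle\pm\sqrt{\tfrac{q-1}{2q}}\,|1\rangle .
\]
The reflection $\tau=|0\rangle\langle0|-|1\rangle\langle1|$ exchanges $e_+$ and $e_-$. The Jordan--Wigner operators $\mathsf a_y=\big(\prod_{z<y}\tau_z\big)|0\rangle\langle1|_y$ satisfy $\{\mathsf a_y,\mathsf a_z\}=0$ and $\{\mathsf a_y,\mathsf a_z^*\}=\delta_{yz}$. Define
\[
d_x=\frac{(q+1)(\mathsf a_x-\mathsf a_{x+1})-(q-1)(\mathsf a_x^*+\mathsf a_{x+1}^*)}{2\sqrt{q^2+1}} .
\]
In $\{d_x,d_x\}$ and in $\{d_x,d_{x+1}\}$, the terms $\pm(q+1)(q-1)$ cancel. Moreover,
\[
\{d_x,d_x^*\}=\frac{2(q+1)^2+2(q-1)^2}{4(q^2+1)}=1,\qquad
\{d_x,d_{x+1}^*\}=\frac{(q-1)^2-(q+1)^2}{4(q^2+1)}=-\kappa .
\]
The anticommutators for bonds at distance at least two vanish.

We have $d_x=\big(\prod_{z<x}\tau_z\big)d$, where $d$ is a fixed operator acting on the sites $x$ and $x+1$. Since $d^2=0$ and $dd^*+d^*d=I$, the operator $dd^*$ is the orthogonal projection onto $\ker d$, and this kernel has dimension two. A direct computation shows that $d$ annihilates
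\[
(q+1)|00\rangle+(q-1)|11\rangle\qquad\text{and}\qquad|01\rangle+|10\rangle .
\]
These vectors are proportional to $e_+\otimes e_+\pm e_-\otimes e_-$. Hence $d_xd_x^*=\Pi_x$ on $\Vc^{\otimes n}$.

Finally, $\prod_{z<x}\tau_z$ permutes the vectors $e_\omega$. So $d_x^*e_\omega$ is a combination of at most four vectors $e_{\omega'}$, with coefficients bounded in terms of $q$ only. This gives $|d_xf|_\infty\le C_1|f|_\infty$.

\end{document}
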